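\documentclass[11pt,leqno,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\q}{\mathbf q}
\newcommand{\T}{\mathsf T}
\newcommand{\CC}{\mathcal C}
\newcommand{\XX}{\mathcal X}
\newcommand{\BB}{\mathcal B}
\newcommand{\LL}{\mathcal L}
\newcommand{\bI}{\mathbf I}
\newcommand{\bG}{\mathbf G}
\newcommand{\bN}{\mathbf N}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[Small values of quadratic forms at $S$-integral points]
{The optimal exponent for small values of quadratic forms at $S$-integral points}
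\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We find the optimal exponent in the effective Oppenheim conjecture, and in its
$S$-arithmetic version, for forms of large real rank. Suppose that the real component of a
quadratic form $\q$ on $\QQ_S^n$ has at least $s_0$ positive and $s_0$ negative
eigenvalues, where $s_0$ is an absolute constant. Then the inequalities
$|\q_p(x)|_p\le\delta_p$, $p\in S$, have a non-zero integral solution of norm
$$O\Big(\big(\textstyle\prod_{p\in S}\delta_p\big)^{-1/2-\epsilon}\Big).$$
No Diophantine condition is imposed, and the exponent $1/2$ cannot be lowered for any $S$
or any $n$.

In two classical cases twelve variables suffice. Every homogeneous quadratic congruence
modulo $m$ in $n\ge12$ variables has a non-zero solution of norm $O(m^{1/2+\epsilon})$,
which proves a conjecture of Heath-Brown for these $n$. Every real quadratic form in
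$n\ge12$ variables comes within $O(N^{-2+\epsilon})$ of an integer at a non-zero integral
point of norm at most $N$.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $Q$ be a non-degenerate indefinite real quadratic form in $n\ge5$ variables. Oppenheim
conjectured that $|Q(x)|\le\delta$ has a non-zero integral solution for every $\delta>0$.
Margulis \cite{Mar} proved this, and showed that three variables are enough when $Q$ is
irrational. The question we study is how large the smallest solution can be.

There is a limit which no increase in the number of variables removes. The form
\begin{equation}\label{e:sqrt2}
Q(x)=\sqrt2\,(x_1^2+\dots+x_r^2)-(x_{r+1}^2+\dots+x_n^2)
\end{equation}
satisfies $|Q(x)|\gg\|x\|^{-2}$ at all non-zero integral points, so a solution must have
norm $\gg\delta^{-1/2}$. We prove that once the real rank exceeds an absolute constant, no
form is essentially worse than this one, and that the same holds at several places
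simultaneously.

\subsection{The Effective Oppenheim Conjecture}
The number of integral points in a large ball at which $Q$ lies in a fixed interval is
described by theorems of Dani and Margulis \cite{DM}, of Eskin, Margulis and Mozes
\cite{EMM,EMM2}, and of Kim \cite{Kim}. These asymptotic formulas do not bound the first
solution in terms of $\delta$.

For diagonal forms in five variables, Birch and Davenport \cite{BD} found a solution of norm
$\ll\delta^{-2-\epsilon}$. Buterus, G\"otze and Hille \cite{BGH} replaced $2$, still for
diagonal forms, by the exponent in Schlickewei's bound \cite{Schl} for zeros of integral
forms. In signature $(s,s)$ this exponent is $\frac12\cdot\frac{s+1}{s-2}$. For general
forms there are bounds in terms of the signature due to Cook \cite{Cook}. Buterus, G\"otze,
Hille and Margulis \cite{BGHM} obtained a polynomial bound for every $n\ge5$; their exponent
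is $12$ for $n=5$ and is always greater than $1$. Lindenstrauss, Mohammadi, Wang and Yang
\cite{LMWY} proved an effective theorem with a polynomial rate for ternary forms. For almost
every form the exponent $1/(n-2)+\epsilon$ is admissible \cite{AM}. As far as we know, the
optimal exponent valid for all forms was not known in any signature.

\subsection{The $S$-arithmetic Oppenheim Conjecture}
Let $S_f$ be a finite set of primes, possibly empty, and let $S=\{\infty\}\cup S_f$. Write
$\QQ_\infty=\RR$ and $\QQ_S=\prod_{p\in S}\QQ_p$, and let $\ZZ_S$ be the ring of rational
numbers whose denominators involve only primes of $S_f$. We use the Euclidean norm
$\|\cdot\|=\|\cdot\|_\infty$ on $\RR^n$ and the maximum norm $\|\cdot\|_p$ on $\QQ_p^n$. A
quadratic form on $\QQ_S^n$ is a family $\q=(\q_p)_{p\in S}$ of forms over the fields
$\QQ_p$.

Borel and Prasad \cite{BP} showed that a non-degenerate irrational isotropic form $\q$ in
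$n\ge3$ variables takes values at non-zero points of $\ZZ_S^n$ which are small at all places
of $S$ at once. Han, Lim and Mallahi-Karai \cite{HLM} counted such points asymptotically, for
a fixed target, when $n\ge5$ and for certain forms with $n=4$. Their paper is the starting
point of ours. We let the target shrink, and ask when the count first becomes non-trivial.

If only the finite places are constrained, this is an old problem on congruences. Let
$B_n(m)$ be the least number such that, for every integral form $F$ in $n$ variables,
$F(x)\equiv0\pmod m$ has a non-zero solution of norm at most $B_n(m)$. Sums of squares show
that $B_n(m)\ge m^{1/2}$. Schinzel, Schlickewei and Schmidt \cite{SSS} proved
$B_n(m)\ll m^{1/2+1/(2n)}$ for odd $n$. Heath-Brown conjectured that
\begin{equation}\label{e:HB}
B_n(m)\ll m^{1/2+\epsilon}\qquad(n\ge4);
\end{equation}
see \cite{HB3}. He proved this when $m$ has at most two prime factors, and obtained
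$B_n(m)\ll m^{1/2+3/n^2+\epsilon}$ for all $m$ and even $n$ \cite{HB1,HB2}.

The real analogue of \eqref{e:HB} asks for the best exponent $c_n$ in
$$\min_{0<\|x\|\le N}\dist(Q(x),\ZZ)\ll N^{-c_n+\epsilon},$$
uniformly in the real form $Q$. The form $\sqrt2\|x\|^2$ shows that $c_n\le2$. Following
Heilbronn and Danicic, the papers \cite{SSS,BH,HB2} give admissible exponents which are less
than $2$ and tend to $2$ as $n\to\infty$. See \cite[Chapter 9]{Baker} for an account of
both problems.

\subsection{Statements of results}
The \emph{real rank} of a real quadratic form with $r$ positive and $s$ negative eigenvalues
is $\min(r,s)$. We normalize each $\q_p$, $p\in S_f$, to have coefficients in $\ZZ_p$. The
numbers $\delta_p$, $p\in S$, always lie in $(0,1]$, and $\delta_p$ is a power of $p$ for
$p\in S_f$.

\begin{theorem}\label{t:main}
There is an absolute constant $s_0$ with the following property. Let $\q$ be a quadratic
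form on $\QQ_S^n$ such that $\q_\infty$ has real rank at least $s_0$, and let $\epsilon>0$.
Then for all $(\delta_p)_{p\in S}$ there is a non-zero $x\in\ZZ^n$ with
$$|\q_p(x)|_p\le\delta_p\quad(p\in S),\qquad
\|x\|\le C\Big(\prod_{p\in S}\delta_p\Big)^{-1/2-\epsilon}.$$
The constant $C$ depends only on $\epsilon$ and $\q_\infty$. It is uniform as $\q_\infty$
varies over a compact set of forms of real rank at least $s_0$.
\end{theorem}

In particular, $C$ depends neither on $S$ nor on the $p$-adic components of $\q$. For
$S=\{\infty\}$ the theorem says that $\min_{0<\|x\|\le N}|Q(x)|\ll N^{-2+\epsilon}$, in
agreement with \eqref{e:sqrt2}.

As in \cite{HLM}, an $S$-time is a family $\T=(T_p)_{p\in S}$ with $T_p$ a power of $p$ for
$p\in S_f$, and $\|\T\|=\prod_{p\in S}T_p$. We assume that $T_p\ge1$ for all $p\in S$.

\begin{corollary}\label{c:time}
Let $\q$ be as in Theorem \ref{t:main} and let $0<\epsilon<1$. There is a constant $C$ such
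that, whenever
$$\prod_{p\in S}\delta_p\ge C\|\T\|^{-2+\epsilon}\qquad\text{and}\qquad
T_\infty^2\prod_{p\in S_f}\delta_p\ge C\|\T\|^{\epsilon},$$
some non-zero $v\in\ZZ_S^n$ satisfies $\|v\|_p\le T_p$ and $|\q_p(v)|_p\le\delta_p$ for all
$p\in S$.
\end{corollary}

For congruences far fewer variables are needed, and the ball can be replaced by any symmetric
convex body, as in Minkowski's theorem.

\begin{theorem}\label{t:cong}
Let $n\ge12$ be even and let $\epsilon>0$. There is $C=C(n,\epsilon)$ with the following
property. Let $F$ be a quadratic form taking integer values on a lattice
$\Lambda\subset\RR^n$, and let $m$ be a positive integer. Then every symmetric convex body
of volume at least $Cm^{n/2+\epsilon}\det\Lambda$ contains a non-zero $x\in\Lambda$ with
$m\mid F(x)$. In particular, \eqref{e:HB} holds for every $n\ge12$.
\end{theorem}

\begin{theorem}\label{t:mod1}
Let $n\ge12$ and $\epsilon>0$. For every real quadratic form $Q$ in $n$ variables and every
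$N\ge1$ there is $x\in\ZZ^n$ with
$$0<\|x\|\le N,\qquad\dist(Q(x),\ZZ)\le C(\epsilon)N^{-2+\epsilon}.$$
Thus $c_n=2$ for all $n\ge12$.
\end{theorem}

The next theorem shows that the exponent in Theorem \ref{t:main} is optimal, and that a
hypothesis on the real rank cannot be avoided.

\begin{theorem}\label{t:sharp}
Let $r,s\ge1$ and $n=r+s$.
\begin{enumerate}
\item For every $S$ there is a non-degenerate form $\q$ on $\QQ_S^n$, with $\q_\infty$ of
signature $(r,s)$, such that
$\prod_{p\in S}|\q_p(v)|_p\gg\prod_{p\in S}\|v\|_p^{-2}$ for all non-zero $v\in\ZZ_S^n$.
\item If $s\le3$, there is a compact set of real forms of signature $(r,s)$ which contains,
for arbitrarily small $\delta$, a form $Q$ such that every non-zero integral solution of
$|Q(x)|\le\delta$ has norm $\gg\delta^{-2/3}$.
\end{enumerate}
\end{theorem}

The proofs use theta sums and the symplectic lattices attached to them, as in Davenport
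\cite{Dav} and in \cite{BGHM}. If there is no small solution, then for some $A$ the theta sum
is at least $1/A$ times its maximum at about $A$ frequencies. The method of \cite{SSS} uses
one such frequency to replace the form by a rational one, and then applies Minkowski's
theorem. Both steps lose a fixed power in the final bound.

We use two or three frequencies at a time. Their lattices of approximate periods have a large
intersection, and on this intersection the rational approximations satisfy a linear relation
with small integer coefficients. Such a relation essentially determines the last frequency, so
there are far fewer than $A$ frequencies. The argument fails only when the approximations are
proportional. In that case a large common factor can be divided out, and we are left with a
smaller problem of the same kind. Comparing rational approximations at different frequencies
goes back, for diagonal forms, to Birch and Davenport \cite{BD}. The alternative between
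Fourier analysis and passage to a smaller problem is in the spirit of Maynard \cite{May}.

Theorem \ref{t:main} is proved in Sections \ref{s:passage}--\ref{s:minor}. The proofs of
Theorems \ref{t:cong} and \ref{t:mod1}, in Sections \ref{s:cong} and \ref{s:mod1}, are
independent of those three sections.

\begin{remark}
Our proof gives $s_0=2\cdot10^5$, and we have not tried to optimize this value. We expect
Theorem \ref{t:main} to hold with $s_0=4$. Theorems \ref{t:cong} and \ref{t:mod1} leave the
cases $4\le n\le11$ open.
\end{remark}

\begin{remark}
As in Oppenheim's original question, the value zero is allowed, so irrationality plays no
role. In particular, an integral form of real rank at least $s_0$, with all eigenvalues of
absolute value comparable to $H$, has a non-trivial zero of norm $\ll H^{1/2+\epsilon}$.
\end{remark}

\section{Preliminaries}
We write $e(t)=e^{2\pi it}$, and $\tau(m)$ for the number of divisors of $m$. Implied
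constants may depend on the dimension and on the parameters $\epsilon,s,\kappa,\beta$. They
do not otherwise depend on the forms, lattices and moduli under consideration.

\subsection{Quadratic forms}
For a real quadratic form $\Phi$, let $|\Phi|$ be the largest absolute value of a
coefficient. Let $B_\Phi$ be the symmetric matrix with
$$\Phi(x+y)-\Phi(x)-\Phi(y)=y\cdot B_\Phi x,$$
so that $2\Phi(x)=x\cdot B_\Phi x$. An \emph{integer form} on a lattice $\Lambda$ is a
quadratic form taking integer values on $\Lambda$. The following lemma is the argument of
\cite{SSS}.

\begin{lemma}\label{l:iso}
Let $F$ be an integer form on a lattice $\Lambda$ of rank $k$. Then $F$ is divisible by $m$
on a sublattice of index at most $m^{\lfloor k/2\rfloor+1}$. Hence a closed symmetric convex
body of volume at least $2^km^{\lfloor k/2\rfloor+1}\det\Lambda$ contains a non-zero
$x\in\Lambda$ with $m\mid F(x)$.
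\end{lemma}

\begin{proof}
Let $p\mid m$ be prime, and let $W$ be a maximal subspace of $\Lambda/p\Lambda$ on which $F$
vanishes. The induced form on $W^\perp/W$ has no non-trivial zero. By Chevalley's theorem,
$k-2\dim W\le\dim W^\perp/W\le2$. So $W$ has codimension at most $\lfloor k/2\rfloor+1$.
Repeat the argument with $F/p$ and $m/p$ on the preimage of $W$. The last assertion follows
from Minkowski's theorem.
\end{proof}

\subsection{Systems}
The conditions at the finite places combine into one congruence. This leads to the following
terminology.

\begin{definition}
A \emph{system} on a lattice $\Lambda$ is a triple $(G,F,m)$, where $G$ is a real quadratic
form, $F$ is an integer form on $\Lambda$, and $m$ is a positive integer. A \emph{solution}
is a non-zero $x\in\Lambda$ with $|G(x)|<1$ and $m\mid F(x)$. The system is \emph{integral}
if $G$ is an integer form on $\Lambda$.

The form $G$, or the system, has \emph{type} $(s,\kappa)$ and \emph{size} $L$ if
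$|G(x)|\le L\|x\|^2$ for all real $x$, and there are real subspaces $V_\pm$ of dimension $s$
with $\pm G(x)\ge\kappa L\|x\|^2$ on $V_\pm$. The \emph{height} of the system is then $Lm$.
\end{definition}

Here $s\ge1$ and $\kappa>0$. An integral system on $\ZZ^n$ has size at least $1/2$, because
$G$ is non-zero at a standard basis vector or at a sum of two of them.

\begin{lemma}\label{l:gamma}
Let $(G,F,m)$ be a system on $\Lambda$. Suppose that $(G,F)$ maps $\Lambda$ into a lattice
$\Gamma\subset\RR\times\ZZ$ which contains $(0,m)$ and has covolume $d$ in $\RR^2$. Then
there is an integral system $(G/d_1,F',m/d_2)$ on $\Lambda$, with $d_1d_2=d$, all of whose
solutions satisfy $G(x)=0$ and $m\mid F(x)$. If $\Gamma\subset\ZZ^2$, then $d_1$ is an
integer.
\end{lemma}

\begin{proof}
The lattice $\Gamma$ has a basis $(d_1,c),(0,d_2)$ with $d_1>0$ and $d_2\mid m$. Hence
$G=d_1G'$ and $F=cG'+d_2F'$ with integer forms $G'$ and $F'$.
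\end{proof}

\subsection{Test functions}
Fix a smooth radial function $w\ge0$ on $\RR^n$, supported in the unit ball, with $w\ge1$ on
the ball of radius $1/2$. We also use Selberg's minorant
$$\psi(u)=\frac{\sin^2\pi u}{\pi^2u^2(1-u^2)}.$$
It satisfies $\psi(0)=1$ and $\psi(u)\le0$ for $|u|\ge1$. Its Fourier transform $\hat\psi$ is
real, even, continuous and supported in $[-1,1]$, and $\hat\psi(0)=1$.

\section{The Geometry of Numbers}
Let $\LL$ be a lattice in a $k$-dimensional normed space with unit ball $\BB$, and let
$\lambda_1\le\dots\le\lambda_k$ be its successive minima. We use the following standard
facts; see \cite[Chapter VIII]{Cas} and \cite[Chapter 12]{Dav}.
\begin{enumerate}
\item[(G1)] We have $\lambda_1\cdots\lambda_k\asymp\det\LL/\vol\BB$, and $\LL$ has a basis
whose $i$th vector has norm $\asymp\lambda_i$.
\item[(G2)] We have $\#(\LL\cap\rho\BB)\asymp\prod_i\max(1,\rho/\lambda_i)$. Any translate of
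a bounded dilate of $\rho\BB$ contains $\ll\#(\LL\cap\rho\BB)$ points of $\LL$.
\item[(G3)] For a Euclidean norm, the minima $\lambda_i^*$ of the dual lattice $\LL^*$
satisfy $\lambda_i\lambda^*_{k+1-i}\asymp1$.
\end{enumerate}

\subsection{Symplectic lattices and theta sums}
The next two lemmas are forms of Davenport's shrinking lemma and of Weyl's inequality. Let
$\Lambda\subset\RR^n$ be a lattice of full rank.

\begin{lemma}\label{l:symp}
Let $B$ be a real symmetric matrix and let $a,b>0$. The minima of $\Lambda\times\Lambda^*$
for the norm $\max(\|x\|/a,\|Bx-y\|/b)$ satisfy $\lambda_{n+1}\gg(ab)^{-1/2}$.
\end{lemma}

\begin{proof}
By scaling we may assume that $ab=1$. Since $B$ is symmetric, the map $(u,v)\mapsto(v,-u)$
sends the lattice $\{(x/a,a(Bx-y))\}$ onto its dual. So (G3) gives
$\lambda_n\lambda_{n+1}\asymp1$.
\end{proof}

\begin{lemma}\label{l:weyl}
Let $\Phi$ be a real quadratic form, let $\nu=N^n/\det\Lambda$, and put
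$\theta=\sum_{x\in\Lambda}w(x/N)e(\Phi(x))$. For $0<\rho\le N$,
$$\#\big\{(x,y)\in\Lambda\times\Lambda^*:\|x\|\le\rho,\ \|B_\Phi x-y\|\le\rho/N^2\big\}
\gg\frac{|\theta|^2}{\nu^2}\cdot\frac{\rho^n}{\det\Lambda}.$$
\end{lemma}

\begin{proof}
We have
$$|\theta|^2=\sum_{x\in\Lambda}e(\Phi(x))\sum_{x'\in\Lambda}
w\Big(\frac{x+x'}N\Big)w\Big(\frac{x'}N\Big)e(x'\cdot B_\Phi x).$$
The inner sum vanishes unless $\|x\|\le2N$. By Poisson summation it is
$\ll\nu\sum_{y\in\Lambda^*}(1+N\|B_\Phi x-y\|)^{-3n}$. The second part of (G2) now gives the
case $\rho=N$. Apply Lemma \ref{l:symp} with $a=N$ and $b=1/N$. Only the first $n$ minima can
be small, so by (G2) shrinking the ball by the factor $\rho/N$ reduces the count by a factor
at most $O((N/\rho)^n)$.
\end{proof}

\subsection{Intersections and frames}

\begin{lemma}\label{l:int}
Let $X_1,\dots,X_k$ be subsets of $\Lambda\cap\BB$, where $\BB$ is a symmetric convex body.
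Then
$$\#\bigcap_{i=1}^k(X_i-X_i)\ge\frac{\#X_1\cdots\#X_k}{\#(\Lambda\cap2\BB)^{k-1}}.$$
\end{lemma}

\begin{proof}
Divide the tuples $(x_1,\dots,x_k)\in X_1\times\dots\times X_k$ into classes according to
$(x_2-x_1,\dots,x_k-x_1)$. Subtract one member of the largest class from each member of that
class. The results have the form $(x,\dots,x)$, with distinct $x$.
\end{proof}

\begin{lemma}\label{l:frame}
There is $C_0=C_0(n)\ge1$ with the following property. Let $0\le j<n$ and $\rho\ge1$, and let
$X\subset\ZZ^n$ consist of at least $C_0\rho^{n-j-1}$ vectors of norm at most $2\rho$. Then
there are vectors $v_1,\dots,v_{n-j}$, each a sum of at most $C_0\rho$ elements of
$X\cup(-X)$, such that the map $Uu=2\sum_au_av_a$ satisfies
\begin{equation}\label{e:frame}
\rho\|u\|\le\|Uu\|\le C_0\rho\|u\|\qquad(u\in\RR^{n-j}).
\end{equation}
\end{lemma}

\begin{proof}
Let $l$ be the dimension of the span of $X$. Choose $l$ elements of $X$ spanning a
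parallelepiped of maximal volume, and let $P$ be the matrix with these columns. By Cramer's
rule, $X\subset P[-1,1]^l$. Let $\omega_1\ge\dots\ge\omega_l$ be the singular values of $P$,
so that $\omega_1\ll\rho$. The balls of radius $1/2$ around the points of $X$ are disjoint,
and comparing volumes gives $\#X\ll\prod_i(1+\omega_i)$. If $C_0$ is large, it follows that
$l\ge n-j$ and $\omega_{n-j}\ge1$.

Thus there are orthonormal vectors $f_a=Pc_a$, $1\le a\le n-j$, with $\|c_a\|\le1$. Round
$2n^2\rho c_a$ to the nearest integral vector, and let $v_a$ be its image under $P$. Then
$\|v_a-2n^2\rho f_a\|\le n\rho$, which gives \eqref{e:frame}.
\end{proof}

\section{Passage to exponential sums}\label{s:passage}
We prove Theorem \ref{t:main} by improving the exponent in a bounded number of steps.
Consider the following assertions.
\begin{enumerate}
\item[$\bI(s,\beta)$:] For all $n$ and $\kappa$, and all sufficiently large $N$, every
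integral system on $\ZZ^n$ of type $(s,\kappa)$ and height at most $N^\beta$ has a solution
of norm at most $N$.
\item[$\bG(s,\beta)$:] The same holds for every system of size at least $1/2$, integral or
not.
\end{enumerate}
These systems have height $H\ge1/2$. So both assertions are vacuous for $\beta<0$, and for
$\beta>0$ they provide a solution of norm $\ll H^{1/\beta}$. Throughout Sections
\ref{s:passage}--\ref{s:minor} we put
$$j=36\cdot128=4608.$$

\begin{proposition}\label{p:step}
Let $s>j$ and $0\le\beta<2$.
\begin{enumerate}
\item[(i)] If $\bI(s-j,\beta-\frac1{10})$ holds, then so does $\bI(s,\beta)$.
\item[(ii)] If $\bG(s-j,\beta-\frac1{10})$ holds, and $\bI(s-j,\beta')$ holds for all
$\beta'<2$, then $\bG(s,\beta)$ holds.
\end{enumerate}
\end{proposition}

We prove the two parts together, calling them the \emph{integral case} and the \emph{general
case}. Let $N$ be large. Suppose that $(G_0,F_0,m_0)$ is a system on $\ZZ^n$ of type
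$(s,\kappa)$, size at least $1/2$ and height at most $N^\beta$, which has no solution of norm
at most $N$. In the integral case the system is integral. We shall reach a contradiction in
Section \ref{s:count}.

\subsection{Quotients}
A system $(G,F,m)$ on a sublattice $\Lambda\subset\ZZ^n$, of any rank, is a \emph{quotient of
order $d$} if the following hold:
\begin{itemize}
\item $G=G_0/d_1$ and $m=m_0/d_2$, where $d_1,d_2$ are positive integers with $d_1d_2=d$;
\item every solution of $(G,F,m)$ is a solution of $(G_0,F_0,m_0)$;
\item in the integral case the system is integral, and in the general case $d_1=1$.
\end{itemize}
To a quotient we attach the group
$$\CC=\begin{cases}\QQ/\ZZ\times\ZZ/m\ZZ&\text{in the integral case,}\\
\{0\}\times\ZZ/m\ZZ&\text{in the general case.}\end{cases}$$
For $\xi=(t,h)$ put
$$\Phi_\xi=tG+\frac hmF,\qquad B_\xi=B_{\Phi_\xi}.$$
Changing the representative of $h$, or of $t$ in the integral case, changes $\Phi_\xi$ by an
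integer form on $\Lambda$. If $\chi\in\CC$ has order $k$, then $k\Phi_\chi$ is an integer
form on $\Lambda$.

\begin{lemma}\label{l:divide}
Let $(G,F,m)$ be a quotient of order $d$ on $\Lambda$, and let $\chi\in\CC$ have order $k$.
If $\Phi_\chi$ is an integer form on a sublattice $\Lambda'\subset\Lambda$, then there is a
quotient of order $dk$ on $\Lambda'$.
\end{lemma}

\begin{proof}
In the general case $k$ divides $m$, and divides $F$ on $\Lambda'$, so we take $(G,F/k,m/k)$.
In the integral case, write $\chi=(t,h)$. Apply Lemma \ref{l:gamma} to
$\Gamma=\{(u,v)\in\ZZ^2:tu+hv/m\in\ZZ\}$, which has index $k$ in $\ZZ^2$.
\end{proof}

A \emph{frame of scale $\rho\ge1$ in $\Lambda$} is a linear map $U:\RR^{n-j}\to\RR^n$ which
satisfies \eqref{e:frame} and maps $\ZZ^{n-j}$ into $\Lambda$. We write
$\Phi^U=\Phi\circ U$. If $G$ has type $(s,\kappa)$ and size $L$, then
\begin{equation}\label{e:pull}
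G^U\text{ has type }(s-j,\kappa/C_0^2)\text{ and size }C_0^2L\rho^2,
\quad\text{and}\quad|G^U|\asymp L\rho^2 .
\end{equation}
To see this, intersect $V_\pm$ with the image of $U$.

\begin{lemma}\label{l:order}
Let $(G,F,m)$ be a quotient of order $d$ on a lattice which has a frame $U$ of scale $\rho$.
Then $d\ll N^2\rho^2$. If $\rho\le N^{1/32}$, then $d<N^{1/4}$.
\end{lemma}

\begin{proof}
The system $(G^U,F^U,m)$ on $\ZZ^{n-j}$ has size at least $1/2$ in both cases, and height
$\ll N^\beta\rho^2/d$. This proves the first assertion. The system has no solution of norm at
most $N'=N/(C_0\rho)$. Suppose that $\rho\le N^{1/32}$ and $d\ge N^{1/4}$. Since
$(N')^{\beta-1/10}\gg N^{\beta-1/10}\rho^{-2}$, the ratio of the height to
$(N')^{\beta-1/10}$ is $\ll\rho^4N^{-3/20}\le N^{-1/40}$. This contradicts the hypothesis of
Proposition \ref{p:step}.
\end{proof}

\subsection{Removing primes of small rank}
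For a quotient on a lattice $\Lambda$ of full rank and for $\chi\in\CC$, put
$$R_\chi=\{x\in\Lambda:B_\chi x\in\Lambda^*\}.$$

\begin{proposition}\label{p:local}
There is a quotient $(G,F,m)$ of order $d<N^{1/4}$ on a lattice $\Lambda$ such that
$d\ZZ^n\subset\Lambda\subset\ZZ^n$, $\det\Lambda\le d^{10}$, and
\begin{equation}\label{e:rad}
[\Lambda:R_\chi]\ge(\ord\chi)^{10}\qquad(\chi\in\CC).
\end{equation}
\end{proposition}

\begin{proof}
Start with the original system and $d=1$. Suppose that \eqref{e:rad} fails for some $\chi$ of
prime order $p$, so that $[\Lambda:R_\chi]\le p^9$. Modulo $1$, the form $\Phi_\chi$ is a
homomorphism from $R_\chi$ to $p^{-1}\ZZ/\ZZ$. Its kernel contains $p\Lambda$ and has index at
most $p^{10}$ in $\Lambda$. By Lemma \ref{l:divide} the kernel carries a quotient of order
$dp$, and we pass to it. The conditions $d\ZZ^n\subset\Lambda$ and $\det\Lambda\le d^{10}$
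are preserved.

At every stage $\Lambda$ has $\gg\rho^nd^{-10}$ points of norm at most $\rho$. So Lemma
\ref{l:frame} gives a frame in $\Lambda$ of scale $\rho\asymp d^{10/(j+1)}$. The first part
of Lemma \ref{l:order} gives $d\ll N^3$. Hence $\rho\le N^{1/32}$, and the second part gives
$d<N^{1/4}$. The process therefore stops, and then \eqref{e:rad} holds for all $\chi$ of prime
order.

Now let $\chi$ have order $k$. In dual bases of $\Lambda$ and $\Lambda^*$, the map $kB_\chi$
is an integer matrix. Applying \eqref{e:rad} to $(k/p)\chi$, we see that this matrix has rank
at least $10$ modulo each prime $p\mid k$. So its first ten elementary divisors are prime to
$k$, and \eqref{e:rad} follows.
\end{proof}

We fix this quotient from now on. It has no solution of norm at most $N$. Let $L$ be its size,
that is, the size of $G_0$ divided by $d_1$. Put
$$\sigma=\frac{N^2}{Lm},\qquad\nu=\frac{N^n}{\det\Lambda},\qquad
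\theta(\xi)=\sum_{x\in\Lambda}w(x/N)e(\Phi_\xi(x)).$$
We have
\begin{equation}\label{e:sizes}
dN^{2-\beta}\le\sigma\le N^3,\qquad m\le2N^2,\qquad L\ge\tfrac12N^{-1/4},
\end{equation}
and $L\ge1/2$ in the general case. Lemmas \ref{l:divide} and \ref{l:order} have the following
consequence.

\begin{corollary}\label{c:order}
Let $U$ be a frame in $\Lambda$ of scale at most $N^{1/32}$, and let $\chi\in\CC$. If
$\Phi_\chi^U$ has integer coefficients, then $\ord\chi<N^{1/4}$.
\end{corollary}

In the integral case put $\XX=\RR/\ZZ\times\ZZ/m\ZZ$ and $K(t)=1$. In the general case put
$\XX=[-1,1]\times\ZZ/m\ZZ$ and $K(t)=\hat\psi(t)$. Give $\XX$ the product $d\xi$ of Lebesgue
measure and counting measure. When the integral below is expanded as a sum over
$x\in\Lambda$, every non-zero $x$ contributes at most $0$. Hence
\begin{equation}\label{e:none}
\int_\XX K(t)\theta(\xi)\,d\xi\le mw(0)=o\Big(\frac\nu{LN^2}\Big),
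\end{equation}
where we used $Lm\le N^2$ and $\nu\ge N^{n-5/2}$.

\section{Counting results}\label{s:count}
Let $\mathfrak M\subset\XX$ be the union of the \emph{major arcs}
$$\{\chi+(t,0):|t|\le N^{-7/4}/L\},\qquad\chi\in\CC,\quad\ord\chi<N^{1/4}.$$
They are disjoint, since $N^{-7/4}/L\le2N^{-3/2}$. Let $\mathfrak m=\XX\setminus\mathfrak M$.

\begin{lemma}\label{l:major}
We have $\operatorname{Re}\int_{\mathfrak M}K(t)\theta(\xi)\,d\xi\gg\nu/(LN^2)$.
\end{lemma}

\begin{proof}
Let $\chi$ have order $k<N^{1/4}$. Let $g(\chi)$ be the mean of $e(\Phi_\chi)$ over
$\Lambda/k\Lambda$, and put
$$I(u)=\int w(z)e(uG(z)/L)\,dz.$$
Apply Poisson summation on each coset of $k\Lambda$. The dual lattice lies in
$(dk)^{-1}\ZZ^n$, where $dk<N^{1/2}$, while $|LN^2t|\le N^{1/4}$ on the arc. Repeated
integration by parts in the non-zero terms gives
$$\theta(\chi+(t,0))=\nu\,g(\chi)I(LN^2t)+O(\nu N^{-10}).$$

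The form $G/L$ has at least four eigenvalues of absolute value at least $\kappa$. So
$I(u)\ll(1+|u|)^{-2}$ by stationary phase. The integral $\int_\RR I(u)\,du$ is the value at
$0$ of the continuous density of the image of $w(z)\,dz$ under $G/L$. It is $\gg1$, because
$G/L$ has a zero of norm $1/4$ at which the gradient is $\gg1$. Also $K(t)=1+o(1)$ on the
arcs.

Expanding the square gives $|g(\chi)|^2\le[\Lambda:R_\chi]^{-1}$, so $|g(\chi)|\le k^{-5}$ by
\eqref{e:rad}. The group $\CC$ has at most $k^2$ elements of order $k$. Therefore
$\sum_{\chi\ne0}|g(\chi)|\le\sum_{k\ge2}k^{-3}<1/4$, while $g(0)=1$. The lemma follows on
integrating over each arc and summing over $\chi$.
\end{proof}

For $\sigma\le A\le N^4$ put
$$\Xi(A)=\{\xi\in\mathfrak m:|\theta(\xi)|\ge\nu/A\}.$$
The following estimate is proved in Section \ref{s:minor}.

\begin{proposition}\label{p:minor}
The set $\Xi(\sigma)$ is empty. For $\sigma\le A\le N^4$, the set $\Xi(A)$ has measure
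$\ll A^{3/5}\tau(m)/(LN^2)$.
\end{proposition}

\begin{proof}[Proof of Proposition \ref{p:step}]
Sum over $A=2^i\sigma\le N^4$. The points of $\mathfrak m$ which lie in none of these sets
$\Xi(A)$ have $|\theta|\le2\nu N^{-4}$, and $\XX$ has measure at most $2m$. Hence
$$\int_{\mathfrak m}|\theta(\xi)|\,d\xi\ll
\frac\nu{LN^2}\big(\tau(m)\sigma^{-2/5}+\sigma^{-1}\big)=o\Big(\frac\nu{LN^2}\Big),$$
by \eqref{e:sizes} and the divisor bound. Together with Lemma \ref{l:major}, this contradicts
\eqref{e:none}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
By Proposition \ref{p:step}(i) and induction on $i\le20$, the assertion $\bI(1+ij,\beta)$
holds for $\beta<i/10$. So $\bI(s,\beta)$ holds whenever $s\ge1+20j$ and $\beta<2$. By part
(ii) and a second induction, $\bG(1+20j+ij,\beta)$ holds for $i\le20$ and $\beta<i/10$. Thus
$\bG(s_0,\beta)$ holds for all $\beta<2$, with $s_0=1+40j<2\cdot10^5$.

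Put $m=\prod_{p\in S_f}\delta_p^{-1}$. By the Chinese remainder theorem there is an integer
form $F$ congruent to $\q_p$ modulo $\delta_p^{-1}$ for each $p\in S_f$. The system
$(\q_\infty/\delta_\infty,F,m)$ has type $(s_0,\kappa)$ and size $C_1/\delta_\infty$. Here
$\kappa>0$ and $C_1\ge1$ depend only on a compact set containing $\q_\infty$. Now apply
$\bG(s_0,\beta)$ with $1/\beta=1/2+\epsilon$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:time}]
Let $M=\prod_{p\in S_f}T_p$. Put $\delta'_p=\delta_p/T_p^2$ for $p\in S_f$ and
$\delta_\infty'=\min(1,M^2\delta_\infty)$. The two hypotheses say that
$\prod_{p\in S}\delta'_p\ge C\|\T\|^{-2+\epsilon}$. If $C$ is large, Theorem \ref{t:main}
gives a non-zero $x\in\ZZ^n$ with $\|x\|\le\|\T\|$ and $|\q_p(x)|_p\le\delta_p'$ for all
$p\in S$. Take $v=x/M$.
\end{proof}

\section{Establishing upper bounds on the minor arcs}\label{s:minor}
In this section we prove Proposition \ref{p:minor}. Fix $A$ with $\sigma\le A\le N^4$, and
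put
$$\Xi=\Xi(A),\qquad\rho=A^{1/128}\le N^{1/32},\qquad\eta=\rho^3/N^2.$$
Note that $\rho\to\infty$ as $N\to\infty$. A \emph{frequency} is a pair
$\xi=(t,h)\in[-1,1]\times\ZZ/m\ZZ$. In the integral case we represent the points of $\XX$ by
frequencies with $-1/2\le t<1/2$.

For $0<r\le2N$ let
$$X_\xi(r)=\{x\in\Lambda:\|x\|\le r,\ \dist(B_\xi x,\Lambda^*)\le r/N^2\}.$$
Since $\Lambda^*\subset d^{-1}\ZZ^n$, the nearby point of $\Lambda^*$ is unique. So Lemma
\ref{l:weyl} gives
\begin{equation}\label{e:X}
\#X_\xi(r)\gg\frac{r^n}{A^2\det\Lambda}\qquad(\xi\in\Xi,\ 0<r\le N).
\end{equation}

\subsection{Simultaneous rational approximations}
A frame $U$ of scale $\rho$ in $\Lambda$ is \emph{adapted} to a frequency $\xi=(t,h)$ if there
is a quadratic form $Z_\xi$ on $\RR^{n-j}$ such that
\begin{equation}\label{e:Z}
Z_\xi+\frac hmF^U\text{ has integer coefficients},\qquad|Z_\xi-tG^U|\le C_2\eta.
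\end{equation}
Here $C_2$ is a constant depending on $n$, fixed by the next lemma. The form $Z_\xi$ depends
on $U$, and $mZ_\xi$ has integer coefficients.

\begin{lemma}\label{l:adapt}
Any three elements of $\Xi$ have a common adapted frame.
\end{lemma}

\begin{proof}
We have $\det\Lambda\le d^{10}\le A^{10}$, so $\#X_\xi(\rho)\gg\rho^nA^{-12}$ for
$\xi\in\Xi$. By Lemma \ref{l:int}, applied in $\ZZ^n$, the three sets $X_\xi(2\rho)$ have
$\gg\rho^nA^{-36}=\rho^{n-j}$ common elements. Apply Lemma \ref{l:frame} to these elements.
For each of the three frequencies, $B_\xi v_a$ lies within $O(\rho^2/N^2)$ of $\Lambda^*$. So
$v_b\cdot B_\xi v_a$ lies within $O(\eta)$ of an integer. Since
$$\Phi_\xi^U(u)=2\sum_{a,b}u_au_b\,v_b\cdot B_\xi v_a,$$
there is a form $Y$ with integer coefficients and $|Y-\Phi_\xi^U|\ll\eta$. Take
$Z_\xi=Y-hF^U/m$.
\end{proof}

\begin{lemma}\label{l:minors}
Let $U$ be adapted to $\xi_i=(t_i,h_i)$ for $i=1,2,3$. Consider the matrix whose rows are the
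coefficient vectors of the forms $Z_{\xi_i}$.
\begin{enumerate}
\item Every $2\times2$ minor, multiplied by $m$, is an integer of size $O(\rho^5/\sigma)$.
\item The rows are linearly dependent.
\item If $\sum_ic_iZ_{\xi_i}=0$ with integers $|c_i|\le\rho^6$, then
\begin{equation}\label{e:rel}
\Big|\sum_ic_it_i\Big|\ll\frac{\rho^7}{LN^2},\qquad
\ord\Big(\sum_ic_ih_i\Big)<N^{1/4},
\end{equation}
where the order is taken in $\ZZ/m\ZZ$.
\end{enumerate}
\end{lemma}

\begin{proof}
Each row is an integral vector plus an integer multiple of the fixed vector $F^U/m$. Expand a
minor by multilinearity. The terms containing $F^U$ twice vanish, so every minor lies in
$m^{-1}\ZZ$.

Each row is also $t_iG^U+O(\eta)$, where $|t_i|\le1$ and $\eta\ll|G^U|\asymp L\rho^2$.
Expanding in the same way, we see that a $2\times2$ minor is $O(L\rho^2\eta)$ and a
$3\times3$ minor is $O(L\rho^2\eta^2)$. Now $mL\rho^2\eta=\rho^5/\sigma$, and
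$\rho^5\eta/\sigma=o(1)$. This proves (1) and (2).

In (3), the second condition of \eqref{e:Z} gives $|\sum c_it_i|\,L\rho^2\ll\rho^6\eta$. The
first shows that $(\sum c_ih_i)F^U/m$ has integer coefficients, so Corollary \ref{c:order}
applies.
\end{proof}

Since $\rho^7\le N^{7/32}$, part (3) shows that a frequency with $Z_\xi=0$ lies in
$\mathfrak M$. Hence $Z_\xi\ne0$ for every $\xi\in\Xi$ and every frame adapted to $\xi$.

\subsection{Proportional approximations}

\begin{lemma}\label{l:intcase}
In the integral case, let $U$ be adapted to $\xi\in\Xi$. Then $Z_\xi$ is not a multiple of
$G^U$.
\end{lemma}

\begin{proof}
Let $\xi=(t,h)$, and suppose that $Z_\xi=t'G^U$. Then $t'$ is rational, and
$\chi=(t',h)\in\CC$ is such that $\Phi_\chi^U$ has integer coefficients. By Corollary
\ref{c:order}, $\ord\chi<N^{1/4}$. Also $|t-t'|\ll\eta/(L\rho^2)=\rho/(LN^2)$. So
$\xi\in\mathfrak M$, a contradiction.
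\end{proof}

\begin{lemma}\label{l:gencase}
In the general case, let $U$ be adapted to $\xi\in\Xi$. Suppose that $Z_\xi=bZ$, where $b$ is
an integer and $Z+h_0F^U/m$ has integer coefficients for some $h_0\in\ZZ$. Then
$|b|\ll\rho^5\sigma^{-1/2}$.
\end{lemma}

\begin{proof}
Let $\xi=(t,h)$, and let $C_3$ be a large constant. The form $mZ$ is non-zero and has integer
coefficients. If $|t|L\rho^2\le C_3\eta$, then, since $L\ge1/2$,
$$|b|\le m|Z_\xi|\ll m\eta=\frac{\rho^3}{L\sigma}\ll\frac{\rho^3}\sigma .$$

Now assume that $|t|L\rho^2>C_3\eta$. By \eqref{e:pull} and \eqref{e:Z}, the form $Z$ has type
$(s-j,\kappa')$, with $\kappa'\gg1$, and size $\asymp|t|L\rho^2/|b|$. The pair $(Z,F^U)$ maps
$\ZZ^{n-j}$ into
$$\Gamma=\{(z,v)\in\RR\times\ZZ:z+h_0v/m\in\ZZ\},$$
a lattice of covolume $1$ containing $(0,m)$. Lemma \ref{l:gamma} gives an integral system on
$\ZZ^{n-j}$ of type $(s-j,\kappa')$ and height
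$$H'\asymp\frac{|t|\,Lm\rho^2}{|b|}=\frac{|t|N^2\rho^2}{|b|\sigma}\ll N^3 .$$
Apply $\bI(s-j,\beta')$, with $\beta'$ so close to $2$ that
$3(2/\beta'-1)\le(2-\beta)/2$. We obtain a non-zero $u\in\ZZ^{n-j}$ with
$$Z(u)=0,\qquad m\mid F^U(u),\qquad\|u\|^2\ll(H')^{2/\beta'}\ll H'\sigma^{1/2}.$$
Put $x=Uu$. Then $x$ is a non-zero point of $\Lambda$ with $m\mid F(x)$, and
$$|G(x)|\ll\frac{\eta\|u\|^2}{|t|}\ll\frac{\rho^5}{|b|\sigma^{1/2}},\qquad
\frac{\|x\|^2}{N^2}\ll\frac{\rho^4}{|b|\sigma^{1/2}} .$$
There is no solution of norm at most $N$, so $|b|\ll\rho^5\sigma^{-1/2}$.
\end{proof}

\subsection{Counting the frequencies}

\begin{lemma}\label{l:fibre}
Let $(t,h)$ and $(t,h')$ belong to $\Xi$, and suppose that $h-h'$ has order
$k\le N^{11/16}$. Then $k\ll A^{2/5}$.
\end{lemma}

\begin{proof}
Put $\chi=(0,h-h')$. Since $d\ZZ^n\subset\Lambda$, the lattice $\Lambda$ has $\ll\nu$ points of
norm at most $2N$. By \eqref{e:X} and Lemma \ref{l:int}, the sets $X_{(t,h)}(2N)$ and
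$X_{(t,h')}(2N)$ have $\gg\nu/A^4$ common elements $x$. For each of them
$\dist(B_\chi x,\Lambda^*)\le4/N$. Both $B_\chi x$ and $\Lambda^*$ lie in $(dk)^{-1}\ZZ^n$,
and $dk\le N^{15/16}$. Hence $x\in R_\chi$. But $R_\chi$ contains $dk\ZZ^n$, so by
\eqref{e:rad} it has $\ll\nu/k^{10}$ points of norm at most $2N$. Thus $k^{10}\ll A^4$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:minor}]
Suppose that $\Xi$ is not empty. We claim that $A\ne\sigma$, and that there are frequencies
$\xi_1,\xi_2$ such that every $\xi_3\in\Xi$ satisfies \eqref{e:rel} for some integers
$|c_i|\le\rho^6$ with $c_3\ne0$.

It is enough for the second assertion to find $\xi_1,\xi_2$ with the following property: for
every $\xi_3\in\Xi$ there is a frame, adapted to all three frequencies, in which $Z_{\xi_1}$
and $Z_{\xi_2}$ are independent. Indeed, choose two columns on which their minor is non-zero.
By Lemma \ref{l:minors}(2) and Cramer's rule, $\sum c_iZ_{\xi_i}=0$, where the $c_i$ are, up
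to sign, $m$ times the three minors on these columns, and $c_3\ne0$. Parts (1) and (3) of that
lemma then give \eqref{e:rel}.

In the integral case take $\xi_1=(1,0)$. Every frame of scale $\rho$ in $\Lambda$ is adapted
to it, with $Z_{\xi_1}=G^U$. Take any $\xi_2\in\Xi$. The required property follows from Lemmas
\ref{l:adapt} and \ref{l:intcase}. Moreover, Lemma \ref{l:minors}(1) now gives
$\sigma\ll\rho^5=A^{5/128}$, so $A\ne\sigma$.

In the general case, Lemma \ref{l:gencase} with $b=1$ gives $\sigma^{1/2}\ll A^{5/128}$, so
again $A\ne\sigma$. Fix $\xi_1\in\Xi$. Suppose that there is $\xi_2\in\Xi$ such that
$Z_{\xi_1}$ and $Z_{\xi_2}$ are independent in every frame adapted to both. Then Lemma
\ref{l:adapt} gives the required property. If there is no such $\xi_2$, then each
$\xi_3\in\Xi$ has a frame in which
$$Z_{\xi_1}=bZ,\qquad Z_{\xi_3}=aZ,$$
with coprime non-zero integers $a,b$. The form $Z$ is an integer combination of $Z_{\xi_1}$
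and $Z_{\xi_3}$. So Lemma \ref{l:gencase} applies to both frequencies, and gives
$|a|,|b|\le\rho^6$. Lemma \ref{l:minors}(3) then yields \eqref{e:rel} with $\xi_2=\xi_1$ and
$(c_1,c_2,c_3)=(a,0,-b)$. This proves the claim.

There are $O(\rho^{18})$ triples $(c_1,c_2,c_3)$. Fix one, and consider the points
$\xi_3=(t,h)\in\Xi$ which satisfy \eqref{e:rel}. Their coordinate $t$ lies in an interval of
length $O(\rho^7/(LN^2))$. If $(t,h)$ and $(t,h')$ are two such points, then $c_3(h-h')$ has
order less than $N^{1/2}$. So $h-h'$ has order at most $\rho^6N^{1/2}\le N^{11/16}$, and by
Lemma \ref{l:fibre} its order is $O(A^{2/5})$. The group $\ZZ/m\ZZ$ has $O(A^{2/5}\tau(m))$
such elements. Therefore $\Xi$ has measure
$$\ll\frac{\rho^{25}A^{2/5}\tau(m)}{LN^2}\le\frac{A^{3/5}\tau(m)}{LN^2}.\qedhere$$
\end{proof}

\section{Quadratic congruences}\label{s:cong}
In this section we prove Theorem \ref{t:cong}. Its last assertion follows from the case $n=12$
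by setting the other variables equal to zero. Let $p_0\ge2$ be a large constant, to be chosen
in terms of $n$ and $\epsilon$. The implied constants below do not depend on $p_0$.

\subsection{Reductions}
If $p^2\mid m$, replace $(\Lambda,F,m)$ by $(p\Lambda,F/p^2,m/p^2)$. The determinant grows by
the factor $p^n$, so the hypothesis on the volume is preserved. Thus we may assume that $m$ is
square-free. For each prime $p\le p_0$ dividing $m$, pass to $(p\Lambda,F/p,m/p)$. This only
changes the constant $C$.

Next suppose that $p\mid m$ and that the matrix of $F$, in a basis of $\Lambda$, is singular
modulo $p$. Since $p$ is odd, $F$ modulo $p$ comes from a form in $n-1$ variables. As $n$ is
even, Lemma \ref{l:iso} shows that $p$ divides $F$ on a sublattice of index at most $p^{n/2}$.
Pass to this sublattice, and divide $F$ and $m$ by $p$. The hypothesis on the volume is again
preserved.

If we reach $m=1$, Minkowski's theorem finishes the proof. Otherwise we use (G1) and take $C$
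large. We may then assume the following:
\begin{itemize}
\item $\Lambda=\ZZ^n$, and $B=B_F$ is invertible modulo $m$;
\item $m>1$ is square-free, and all its prime factors exceed $p_0$;
\item the body is the box $|x_i|\le N_i=m^{1/2+\gamma_i}$, where
$\gamma_1\ge\dots\ge\gamma_n$ and $\sum_i\gamma_i=\epsilon$.
\end{itemize}
Suppose that the box contains no non-zero solution. Lemma \ref{l:iso}, applied to the first
$k$ coordinates, gives $\gamma_1+\dots+\gamma_k<1$ for every $k$. For odd $k$ it gives
$\gamma_1+\dots+\gamma_k<1/2$, and we use this for $k=1$ and $k=n-1$. It follows that
\begin{equation}\label{e:gam}
|\gamma_i|<\tfrac12,\qquad\sum_{\gamma_i<0}|\gamma_i|<1,\qquad\sum_i|\gamma_i|<2 .
\end{equation}

Put $V=N_1\cdots N_n$ and
$$\theta(\alpha)=\sum_{x\in\ZZ^n}w(x_1/N_1,\dots,x_n/N_n)\,e(\alpha F(x)).$$
Then $\theta(0)\gg V$, and $\sum_{h\bmod m}\theta(h/m)=mw(0)$. For $d\mid m$, for
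$h\in(\ZZ/d\ZZ)^\times$ and for $\bN'=(N_1',\dots,N_n')$, define
$$D_h(\bN')=\frac{\#\{(x,y)\in\ZZ^{2n}:|x_i|\le N_i',\ |y_i|\le d/N_i',\ y\equiv hBx
\ (\mathrm{mod}\ d)\}}{N_1'\cdots N_n'} .$$
Let $\bN=(N_1,\dots,N_n)$. Lemma \ref{l:weyl}, for the lattice $\prod_iN_i^{-1}\ZZ$ and with
$N=\rho=1$, gives $|\theta(h/d)|\ll VD_h(\bN)^{1/2}$. Hence
\begin{equation}\label{e:cong}
1\ll\frac mV+\sum_{d\mid m,\ d>1}\ \sum_{h\in(\ZZ/d\ZZ)^\times}D_h(\bN)^{1/2}.
\end{equation}

\subsection{Small divisors}
Let $1<d\le m^{1/4}$. The vector $y$ determines $x$ modulo $d$, so
$$D_h(\bN)\ll\prod_i\frac1{N_i}\Big(1+\frac d{N_i}\Big)\Big(1+\frac{N_i}d\Big)
\ll\prod_i\max\Big(\frac d{N_i^2},\frac1d\Big).$$
By \eqref{e:gam}, all $N_i$ exceed $1$, and at most three of them are less than $d$. Thus
$D_h(\bN)\ll d^{6-n}\le d^{-6}$. These divisors contribute $\ll\sum_{d>p_0}d^{-2}\ll1/p_0$ to
\eqref{e:cong}.

\subsection{Large divisors}
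Let $d>m^{1/4}$. Put $N_i'=d^{1/2+\gamma_i}$, so that $1\le N_i'\le\min(N_i,d)$ and
$V':=N_1'\cdots N_n'=d^{n/2+\epsilon}$. The box which defines $D_h(\bN)$ is covered by
$O(V/V')$ translates of the box which defines $D_h(\bN')$. So $D_h(\bN)\ll D_h(\bN')$ by (G2).

\begin{lemma}\label{l:ratio}
For $D>0$, the number of $h\in(\ZZ/d\ZZ)^\times$ with $D_h(\bN')\ge D$ is
$\ll D^{-1/2}d^{-\epsilon/2}\log d$.
\end{lemma}

\begin{proof}
Let $h,h'$ be two such residues. In the definition of $D_h(\bN')$, each $x$ occurs with $O(1)$
vectors $y$. By Lemma \ref{l:int} there are $\gg V'D^2$ vectors $x$ with $|x_i|\le2N_i'$ for
which
$$hBx\equiv y,\quad h'Bx\equiv y'\pmod d,\qquad|y_i|,|y_i'|\le2d^{1/2-\gamma_i}$$
for some $y,y'$. Each $y$ arises from $O(1)$ such $x$, because $B$ is invertible modulo $d$.
Every pair $(y_i,y_i')$ lies in the lattice
$$\LL=\{(u,u')\in\ZZ^2:h'u\equiv hu'\ (\mathrm{mod}\ d)\},$$
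which has determinant $d$. Let $M=d^\mu$ be its first minimum in the maximum norm, so that
$0\le\mu\le1/2$. By (G1) and (G2), the number of possible pairs $(y_i,y_i')$ is $\ll d^{a_i}$,
where
\begin{align*}
a_i&=\max\big(0,\ \tfrac12-\gamma_i-\mu,\ -2\gamma_i\big)\\
&=\tfrac12-\gamma_i-\mu+\max\big(0,|\gamma_i|-\tfrac12+\mu\big)
\le\tfrac12-\gamma_i-\mu+2\mu|\gamma_i| .
\end{align*}
The last step uses convexity and $|\gamma_i|\le1/2$. Summing over $i$ and using \eqref{e:gam},
we get
$$d^{n/2+\epsilon}D^2\ll d^{n/2-\epsilon}M^{-(n-4)}.$$
Since $n\ge12$, it follows that $M\le M_0$, where $M_0^2\asymp D^{-1/2}d^{-\epsilon/2}$.

Now fix $h$ and count the possible $h'$. A shortest vector $(u,u')$ of $\LL$ has both entries
non-zero, since $M<d$. It satisfies $\gcd(u,d)=\gcd(u',d)=g$ for some $g\le M_0$. For given
$g$ there are at most $(2M_0/g)^2$ such vectors, and each determines $h'$ modulo $d/g$. So
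there are at most $\sum_{g\mid d}4M_0^2/g\ll M_0^2\log d$ residues $h'$.
\end{proof}

We have $1/V'\le D_h(\bN')\ll1$. Summing over dyadic ranges, we obtain
$$\sum_{h\in(\ZZ/d\ZZ)^\times}D_h(\bN)^{1/2}\ll d^{-\epsilon/2}(\log d)^2 .$$
By the divisor bound, the divisors $d>m^{1/4}$ contribute $\ll m^{-\epsilon/10}$ to
\eqref{e:cong}. Since $m>p_0$, the right-hand side of \eqref{e:cong} is
$\ll p_0^{-1}+p_0^{-\epsilon/10}$. This is a contradiction if $p_0$ is large, and Theorem
\ref{t:cong} is proved.\qed

\section{Values modulo one}\label{s:mod1}
In this section we prove Theorem \ref{t:mod1}. We may assume that $n=12$, that $\epsilon<1$,
and that $N$ is large. Put $\sigma=N^\epsilon$, $H=N^2/\sigma$ and $B=B_Q$. Suppose that
\begin{equation}\label{e:far}
\dist(Q(x),\ZZ)\ge1/H\qquad\text{for all }x\in\ZZ^{12}\text{ with }0<\|x\|\le N.
\end{equation}
Let $\theta(h)=\sum_{x\in\ZZ^{12}}w(x/N)e(hQ(x))$. By Poisson summation,
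$$\frac1H\sum_{|h|\le H}\hat\psi(h/H)\,e(hu)=\sum_{k\in\ZZ}\psi(H(u+k)),$$
and this is at most $0$ when $\dist(u,\ZZ)\ge1/H$. So
$\sum_{|h|\le H}\hat\psi(h/H)\theta(h)\le Hw(0)$. As $\theta(0)\asymp N^{12}$, we deduce that
$$\sum_{1\le h\le H}|\theta(h)|\gg N^{12}.$$
The terms with $|\theta(h)|\le N^{10}$ are negligible. Hence there is $A\ge1$ such that
$|\theta(h)|\ge N^{12}/A$ for $\gg A/\log N$ integers $h\in[1,H]$.

Let $h_1$ be the largest of these integers, and divide them into classes according to
$\gcd(h,h_1)$. By the divisor bound, some class $\Xi$ satisfies
\begin{equation}\label{e:Xi}
\#\Xi\ge A\sigma^{-1/2}.
\end{equation}
Let $g$ be the value of $\gcd(h,h_1)$ on $\Xi$. Fix $h_2\in\Xi$, and write $h_1=gb$ and
$h_2=ga$. Then $\gcd(a,b)=1$ and $b\ge\#\Xi$. For $v=(x,y)\in\RR^{12}\times\RR^{12}$ put
$$\|v\|_*=\max\big(\|x\|,\ bN^2\|gBx-y\|\big),$$
and let $R=\tfrac12(gb\sigma)^{1/2}$. Note that $R\le N/2$.

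\begin{lemma}\label{l:few}
There are $\ll g^6\sigma^{1/2}$ points $v\in\ZZ^{24}$ with $\|v\|_*\le R$.
\end{lemma}

\begin{proof}
Consider the integer form $F(v)=x\cdot y$. Suppose that $v\in\ZZ^{24}$ is non-zero,
$\|v\|_*\le R$ and $g\mid F(v)$. Then $x\ne0$, since otherwise $\|v\|_*\ge N^2$. Moreover
$$Q(2x)=\frac2g\big(F(v)+x\cdot(gBx-y)\big)$$
lies within $2R^2/(gbN^2)=1/(2H)$ of an integer, and $\|2x\|\le N$. This contradicts
\eqref{e:far}, so no such $v$ exists.

Let $\lambda_i$ be the successive minima of $\ZZ^{24}$ for $\|\cdot\|_*$, attained at
independent vectors $v_i$. Consider the lattice generated by $v_1,\dots,v_k$, and the convex
hull of the points $\pm Rv_i/\lambda_i$, $i\le k$. The ratio of the volume of this body to the
determinant of the lattice is $\asymp\prod_{i\le k}(R/\lambda_i)$. For $k\le11$, Lemma
\ref{l:iso} shows that the ratio is $\ll g^6$. For $k=12$, Theorem \ref{t:cong} shows that it
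is $\ll g^{6+\epsilon/4}\le g^6\sigma^{1/2}$. Finally $\lambda_{13}\gg b^{1/2}N\ge R$ by Lemma
\ref{l:symp}. The assertion follows from (G2).
\end{proof}

Put $\rho=\frac14(gA\sigma^{1/2})^{1/2}$. By \eqref{e:Xi} we have $1\le\rho\le R/2$. Let
$h_3\in\Xi$ be arbitrary. By Lemmas \ref{l:weyl} and \ref{l:int}, there are
$\gg\rho^{12}/A^6\gg g^6\sigma^3$ vectors $x\in\ZZ^{12}$ such that
$$\|x\|\le2\rho,\qquad\|h_iBx-y_i\|\le2\rho/N^2\quad(i=1,2,3)$$
for some $y_1,y_2,y_3\in\ZZ^{12}$. If $ay_1=by_2$, then $y_1=by$ with $y\in\ZZ^{12}$, and
$\|(x,y)\|_*\le2\rho\le R$. By Lemma \ref{l:few} this cannot happen for all these $x$. So for
some $x$ and some coordinate $l$ we have $ay_{1,l}\ne by_{2,l}$.

Consider the integral vectors
$$k=(b,a,h_3/g),\qquad z=(y_{1,l},y_{2,l},y_{3,l}),\qquad c=k\times z .$$
Then $c_3\ne0$ and $c\cdot k=0$. Hence $c_3$ divides $c_1b+c_2a$, and $c$ determines $h_3$.
The vector $z$ lies within $O(\rho/N^2)$ of a real multiple of $k$, and
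$\|k\|\ll b\le N^2/(g\sigma)$. So $\|c\|\le M$, where $M\asymp\rho/(g\sigma)$ does not depend
on $h_3$. In particular $M\ge1$.

For fixed $c_3$, the pair $(c_1,c_2)$ lies in a sublattice of $\ZZ^2$ of index $|c_3|$, since
$\gcd(a,b)=1$. This leaves $\ll M+M^2/|c_3|$ possibilities. Summing over $1\le|c_3|\le M$, we
obtain
$$\#\Xi\ll M^2\log N\ll A\sigma^{-3/2}\log N .$$
This contradicts \eqref{e:Xi}, and proves Theorem \ref{t:mod1}.\qed

\section{Counterexamples}

\begin{proof}[Proof of Theorem \ref{t:sharp}]
(1) Choose a positive non-square integer $D\equiv1\pmod{8\prod_{p\in S_f}p}$. It has a square
root $\alpha_p$ in $\QQ_p$ for every $p\in S$, and we take $\alpha_\infty>0$. Put
$$P_1(v)=v_1^2+\dots+v_r^2,\qquad P_2(v)=v_{r+1}^2+\dots+v_n^2,\qquad\q_p=\alpha_pP_1-P_2 .$$
For non-zero $v\in\ZZ_S^n$, the number $DP_1(v)^2-P_2(v)^2$ is a non-zero element of $\ZZ_S$.
By the product formula,
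$$1\le\prod_{p\in S}|\q_p(v)|_p\,|\alpha_pP_1(v)+P_2(v)|_p
\ll\prod_{p\in S}|\q_p(v)|_p\,\|v\|_p^2 .$$

(2) We use Heath-Brown's ternary example \cite{HB1}. Let $p$ be a large prime, let $a$ be a
quadratic non-residue modulo $p$, and let $b=\lfloor p^{1/3}\rfloor$. Put
$$P_0(x)=(x_1-bx_2)^2-a(x_2-bx_3)^2 .$$
If $p\mid P_0(x)$, then $p$ divides $x_1-bx_2$ and $x_2-bx_3$. Either one of these numbers is
non-zero, or $x$ is an integer multiple of $(b^2,b,1)$. In both cases a non-zero $x$ has norm
$\gg p^{2/3}$.

Choose an integer form $P\equiv P_0\pmod p$ such that the coefficients of $P/p-10\|x\|^2$ have
absolute value at most $1/2$. Restrict $P$ to its first $s$ variables, and put
$$Q(y,x)=y_1^2+\dots+y_r^2-P(x)/p .$$
These forms lie in a fixed compact set of forms of signature $(r,s)$. Take $\delta=1/(2p)$. A
non-zero integral solution of $|Q|\le\delta$ has $Q(y,x)=0$. So $x\ne0$ and $p\mid P(x)$,
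whence $\|x\|\gg\delta^{-2/3}$.
\end{proof}

\begin{remark}
Both hypotheses of Corollary \ref{c:time} are necessary, up to $\epsilon$. The first is
necessary by Theorem \ref{t:sharp}(1). For the second, take $\q_p(v)=v_1^2+\dots+v_n^2$ for
all $p\in S_f$. The product formula then gives
$\|v\|_\infty^2\prod_{p\in S_f}|\q_p(v)|_p\ge1$ for every non-zero $v\in\ZZ_S^n$.
\end{remark}

\end{document}
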